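\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\AC}{\mathcal A}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\SC}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Covers, minimal models and Maslov class rigidity]{Universal covers, minimal models and Maslov class rigidity}
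\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We restrict the Maslov class of displaceable Lagrangian submanifolds which need be neither monotone nor aspherical. Under a condition on $w_2$ that cannot be dropped, such a submanifold bounds a disc of positive area, at most its displacement energy, whose Maslov index is $j+1$ or $2-j$ for a degree $j$ in which the universal cover has real homology. For orientable submanifolds no index can be removed from this list. For relatively spin, rationally elliptic submanifolds we use Kontsevich's formality theorem to replace homology by rational homotopy.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Viterbo \cite{vi} and Polterovich \cite{po1} showed that the Maslov class of a Lagrangian embedding obeys restrictions from which Lagrangian immersions are free. Kerman \cite{ke} carried Viterbo's restrictions over to displaceable Lagrangian submanifolds of closed symplectically aspherical manifolds. His theorem concerns an $n$-dimensional submanifold $L$ with a metric $g$ of nonpositive curvature and Morse--Bott energy functional. It produces a disc of positive area with Maslov index in $[n+1-d_g,n+1]$, or in $[n+1-d_g,n+2]$ if $L$ is not orientable. Here $d_g\in[1,n]$ is the largest dimension of a family of nonconstant closed geodesics. We remove the assumptions on the metric and on the topology of the ambient manifold. Curvature turns out to matter only because it makes the universal cover contractible, and in general the possible indices can be read off from the homology of this cover.

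Throughout, $(M,\om)$ is a connected symplectic manifold of dimension $2n$ which is closed or tame at infinity. We denote by $L$ a closed connected Lagrangian submanifold and by $\widetilde L$ its universal cover. The Maslov index and the area are homomorphisms $\mu$ and $\om$ on $\pi_2(M,L)$, and $N_L\geq0$ is the generator of the image of $\mu$. We call $L$ {\bf displaceable} if $\phi^1_H(L)\cap L=\emptyset$ for a compactly supported Hamiltonian $H$. The displacement energy $e(L)$ is the infimum of $\|H\|=\int_0^1(\max H_t-\min H_t)\,dt$ over all such $H$.

We will use the following condition, due to Zapolsky \cite{za}:
\begin{equation}\tag{O}
w_2(TL)\text{ vanishes on the kernel of }\pi_2(L)\to\pi_2(M).
\end{equation}
It holds if $\pi_2(L)=0$, if $\widetilde L$ is spin, or if $L$ is relatively spin. It does not require $L$ to be orientable.

\begin{Theorem}\label{main}
Let $L$ be a displaceable Lagrangian submanifold which satisfies {\rm (O)}. Then there are a class $A\in\pi_2(M,L)$ and an integer $j\geq0$ with $H_j(\widetilde L;\R)\neq0$ such that
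$$
0<\om(A)\leq e(L)\qquad\text{and}\qquad \mu(A)\in\{j+1,\;2-j\}.
$$
\end{Theorem}

If $L$ is aspherical, then $j=0$ and $\mu(A)\in\{1,2\}$. Kerman's interval contains both $n$ and $n+1$, so it contains the index of a positive multiple of $A$, and his theorem follows. A bound on $N_L$ holds under a much weaker hypothesis than asphericity.

\begin{Theorem}\label{pi2}
If $L$ is displaceable and $\pi_2(L)=0$, then $1\leq N_L\leq n+1$. If in addition $n\geq2$ and $\pi_1(L)$ is infinite, then $N_L\leq n$. The group $\pi_1(L)$ is infinite whenever $\om$ vanishes on $\pi_2(M)$.
\end{Theorem}

\begin{proof}
By Hurewicz's theorem $j\neq2$, so $\mu(A)\neq0$. Moreover $|\mu(A)|\leq\max(2,j+1)$, where $j\leq n$, and $j\leq n-1$ if $\widetilde L$ is not compact. If $\om$ vanishes on $\pi_2(M)$, then $\om(A)>0$ forces $\p A$ to have infinite order.
\end{proof}

Often the list is short. For the product of any closed aspherical manifold with $S^m$, $m\geq2$, it is $\{1,2,m+1,2-m\}$, whatever the dimension of the first factor.

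\medskip
\noindent{\bf Sharpness.}
If $L$ is orientable, then $\mu$ is even, and each $j$ contributes one index. For $j=0$ this is the index $2$ of a circle in $\C$, and $j=1$ does not occur. Known examples show that all the remaining indices are needed, as is condition (O).

\begin{Proposition}\label{sharp}
\begin{enumerate}
\item For every $j\geq2$ there is an $L\subset\C^{j+1}$ with $\widetilde L=\R\times S^j$ for which the indices of the classes of positive area are the numbers $k(j+1)$, $k\geq1$. It is orientable if $j$ is odd.
\item For every even $j\geq2$ there is an orientable $L\subset\C^{j+1}$ with $\widetilde L=\R\times S^j$ for which they are the numbers $k(2-j)$, $k\geq1$.
\item Without {\rm (O)}, Theorem \ref{main} is false in $\C^6$.
\end{enumerate}
\end{Proposition}

\begin{proof}
For (1), take Polterovich's example $\{e^{i\theta}x\mid \theta\in\R,\ x\in S^j\subset\R^{j+1}\}$; see \cite{po2}. Its fundamental group is $\Z$, and the generator of positive area has index $j+1$. Part (2) is \cite[Corollary 1.6]{eems}, where $L=S^1\times S^j$.

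For (3), let $L=\{gg^T\mid g\in U(3)\}$ in the space $\C^6$ of symmetric matrices. The determinant fibres $L$ over the circle. The fibre $SU(3)/SO(3)$ is a simply connected rational homology $5$-sphere, so the list of indices would be $\{1,2,6,-3\}$. The map $Z\mapsto gZg^T$ has squared determinant $(\det g)^8=\det(gg^T)^4$. Hence the generator $\operatorname{diag}(e^{i\theta},1,1)$ of $\pi_1(L)$, which has positive area, has index $4$. No positive multiple of $4$ is on the list.
\end{proof}

Thus $N_L$ can vanish if $\pi_2(L)\neq0$, and the bound $N_L\leq n$ of Theorem \ref{pi2} is attained for every $n\geq4$. After rescaling, the examples fit into a displaceable Darboux ball in any symplectically aspherical manifold of the same dimension.

\medskip
\noindent{\bf Rationally elliptic Lagrangian submanifolds.}
Let $(\Lambda V,d)$ be the Sullivan minimal model of the de Rham algebra of $L$. We call $L$ {\bf rationally elliptic} if $\dim V<\infty$. Examples are products of spheres, compact connected Lie groups, and their quotients by closed connected subgroups. If $L$ is a nilpotent space, then $V^j$ is dual to $\pi_j(L)\otimes\R$ for $j\geq2$.

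\begin{Theorem}\label{elliptic}
Let $L$ be displaceable, oriented, relatively spin and rationally elliptic. Then there is a class $A\in\pi_2(M,L)$ with $0<\om(A)\leq e(L)$ such that either $\mu(A)=2$, or $\mu(A)\in\{j+1,2-j\}$ for some $j$ with $V^j\neq0$.
\end{Theorem}

If the cohomology ring is free graded commutative, then it is the minimal model. This gives the following.

\begin{Theorem}\label{exterior}
Let $L$ be displaceable, oriented and relatively spin, and let $H^*(L;\R)$ be an exterior algebra on generators of odd degrees $j_1\leq\dots\leq j_r$. Then $L$ bounds a disc of positive area whose index is $2$ or one of the $j_i+1$. In particular, $2\leq N_L\leq j_r+1$.
\end{Theorem}

For instance, Audin's equality $N_L=2$ holds for every such $L$ with the real cohomology ring of a torus, aspherical or not. If $L$ is diffeomorphic to $U(k)$, then $N_L\leq2k$, although $n=k^2$. The standard embedding $U(k)\subset\C^{k\times k}$ attains this bound.

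\subsection{Maslov class rigidity and Hofer's geometry}
In \cite{ke}, displaceability is used to find Hamiltonian paths which are not length minimizing. Our restrictions also follow from a hypothesis of this kind. Let $M$ be closed and normalize all Hamiltonians to have mean zero at each time. Let $\rho^+([\phi^t_H])$ be the infimum of the positive Hofer length $\int_0^1\max G_t\,dt$ over all $G$ whose flow is homotopic to $\phi^t_H$ with fixed endpoints.

\begin{Theorem}\label{hofer}
Suppose that $\int_0^1\min_LH_t\,dt>\rho^+([\phi^t_H])$ for some $H$. Then Theorems \ref{main} and \ref{elliptic} hold for $L$ without the assumption of displaceability, with the upper bound on $\om(A)$ omitted.
\end{Theorem}

So if $L$ satisfies (O) and no class of positive area has its index on the list of Theorem \ref{main}, then every $H$ with $H_t|_L\equiv\max H_t$ generates a path which minimizes the positive Hofer length in its homotopy class.

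\subsection{Earlier work on holomorphic discs}
Audin's conjecture for tori in $\C^n$ was proved by Cieliebak and Mohnke \cite{cm}. Fukaya \cite{fu1} gave an argument for displaceable aspherical spin Lagrangians, which Irie \cite{ir} completed in $\C^n$. Three results for other manifolds are closest to Theorem \ref{main}.

First, Fukaya, Oh, Ohta and Ono \cite[Theorem K]{fooo1} restrict the Maslov class of spin Lagrangians with $H^2(L;\mathbb Q)=0$. Their obstruction theory is the source of the numbers $j+1$ and $2-j$, but with $j$ a degree in the homology of $L$ itself. Second, Damian \cite{da} introduced Floer homology on the universal cover and used it to restrict the Maslov class of monotone Lagrangians. Third, Li \cite{li1} recently proved that $N_L\neq0$ for spin Lagrangians in $\C^n$ with $\pi_2(L)=0$; see also \cite{li2} for the case in which the based loop space has homology only in even degrees. Theorem \ref{pi2} adds an upper bound to the theorem of \cite{li1}, sharp for $n\geq4$, and needs neither a spin structure nor $M=\C^n$.

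For monotone Lagrangians, bounds on $N_L$ by the degrees of generators of the cohomology ring are due to Buhovsky \cite{bu} and to Biran and Cornea \cite{bc}. Theorem \ref{exterior} requires no monotonicity.

We prove Theorem \ref{main} by running the obstruction theory of \cite{fooo1} with a local system of infinite rank, as used in other settings in \cite{ab,da}. Orientation lines are built into the coefficients, following \cite{za}; compare \cite{ks}. The deformation problem behind Theorem \ref{elliptic} is modelled on that of \cite{fu1}. Both proofs rely on the theory of Kuranishi structures, in the form stated as Theorem \ref{kur}.

\begin{Remark}
We leave three questions open: whether the odd negative indices in Theorem \ref{main} are needed, whether (O) can be dropped if homology is taken modulo two, and whether Theorem \ref{elliptic} holds when $\dim V=\infty$.
\end{Remark}

\subsection{Organization}
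Section 2 converts our dynamical hypotheses into a perturbation of the Cauchy--Riemann equation. Section 3 turns this into a path of almost complex structures on $\C\times M$. The resulting $A_\infty$ operations are lifted to the universal cover in Section 4 and used to prove Theorem \ref{main} in Section 5. Section 6 adapts the formality theorem to minimal models, and Section 7 proves Theorem \ref{elliptic}. Theorem \ref{hofer} is proved along the way.

\section{HAMILTONIAN PERTURBATIONS AND HOFER LENGTHS}

Fix an $\om$-compatible almost complex structure $J$ which is tame at infinity. Our sign convention is $i_{X_H}\om=-dH$. Let $D\subset\C$ be the closed unit disc.

A {\bf perturbation} is a one-form $K$ on $\C$ with values in $C^\infty(M)$ and with compact support in $\C\times M$. A {\bf $K$-disc} is a smooth map $u\colon(D,\p D)\to(M,L)$ with $(du-X_K)^{0,1}=0$. If $K=K_1\,ds+K_2\,dt$ in a holomorphic coordinate $s+it$, the equation reads $\p_tu-X_{K_2}=J(\p_su-X_{K_1})$. The curvature of $K$ is
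$$
R_K=\big(\p_sK_2-\p_tK_1+\om(X_{K_1},X_{K_2})\big)\,ds\wedge dt .
$$
Expanding $\om(\p_su-X_{K_1},\p_tu-X_{K_2})$ and applying Stokes' theorem gives, for every $K$-disc,
\begin{equation}\label{energy}
0\leq\int_D|\p_tu-X_{K_2}|^2\,ds\,dt=\om(u)-\int_{\p D}K(u)+\int_DR_K(u).
\end{equation}

\begin{Definition}
A perturbation $K$ is {\bf positive with bound $E\geq0$} if
\begin{itemize}
\item[(K1)] for each $\tau\in[0,1]$, every $\tau K$-disc has $\om(u)\geq-E$;
\item[(K2)] every $K$-disc has $\om(u)>0$.
\end{itemize}
\end{Definition}

The next lemma is the usual estimate behind Chekanov's theorem \cite{ch}, in the form given by Oh \cite{oh}.

\begin{Lemma}\label{displace}
If $\phi^1_H(L)\cap L=\emptyset$, then there is a positive perturbation with bound $\|H\|$.
\end{Lemma}

\begin{proof}
Reparametrize time so that $H_t=0$ near $t=0,1$, and identify $D\setminus\{\pm1\}$ conformally with $\R\times[0,1]$. Let $\chi$ be a compactly supported function on $\R$ which increases from $0$ to $1$, equals $1$ on $[-T,T]$, and then decreases. The form $K=\chi(s)H_t\,dt$ is supported in the interior of $D$. The integral of $R_{\tau K}=\tau\chi'H_t\,ds\wedge dt$ along any map is at most $\|H\|$, so \eqref{energy} gives (K1).

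If a $K$-disc has $\om(u)\leq0$, then by \eqref{energy} there is an $s\in[-T,T]$ with $\int_0^1|\p_tu(s,t)-X_H|^2\,dt\leq\|H\|/2T$. If this happened for arbitrarily large $T$, the Arzel\`a--Ascoli theorem would give a time-one trajectory of $X_H$ from $L$ to $L$. Hence (K2) holds for large $T$.
\end{proof}

\begin{Lemma}\label{shorten}
Under the hypothesis of Theorem \ref{hofer}, there is a positive perturbation with some bound $E$.
\end{Lemma}

\begin{proof}
Choose $G$ with $\int\max G_t\,dt<\int\min_LH_t\,dt$, together with a homotopy $\phi_{s,t}$, $s\in[-1,0]$, from $\phi^t_G$ to $\phi^t_H$ with fixed endpoints. After reparametrizing, $\phi_{s,t}$ is independent of $s$ near $s=-1,0$ and of $t$ near $t=0,1$. Write the points of $D\setminus\{0\}$ as $e^{2\pi(s+it)}$.

For $s\in[-1,0]$, let $K_1$ and $K_2$ be the normalized Hamiltonians which generate $\p_s\phi_{s,t}$ and $\p_t\phi_{s,t}$. The maps $(s,t)\mapsto\phi_{s,t}(x)$ are flat sections of the connection $X_K$, so here $R_K$ is constant on $M$. It has mean zero, so it vanishes. For $s\leq-1$, put $K=\chi(s)G_t\,dt$, where $\chi$ increases from $0$ for $s\leq-2$ to $1$ near $s=-1$. Cut $K$ off outside $D$. By \eqref{energy}, every $K$-disc satisfies
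$$
\om(u)\geq\int_0^1\min_LH_t\,dt-\int_0^1\max G_t\,dt>0 .
$$
Finally, (K1) follows from \eqref{energy} because $\tau K$ and $R_{\tau K}$ are uniformly bounded.
\end{proof}

For the rest of the paper we fix a positive perturbation $K$ with bound $E$.

\section{DISCS WITH BOUNDARY ON $S^1\times L$}

Gromov's graph construction \cite{gr} allows us to work with unperturbed discs only. Put $W=\C\times M$, $Y=\p D\times L$ and $P=[0,1]$. For $\tau\in P$ set
$$
J_\tau(\xi,v)=\big(i\xi,\;Jv+\tau X_{K(i\xi)}-\tau JX_{K(\xi)}\big).
$$
These almost complex structures agree with $i\oplus J$ outside a compact set. They are all tamed by $\Omega=\kappa\,\om_\C\oplus\om$ if $\kappa$ is large. We also take $\kappa\,\om_\C(D)>E$. The projection to $\C$ is holomorphic, its fibres carry $J$, and the graph of $u$ is $J_\tau$-holomorphic exactly when $u$ is a $\tau K$-disc.

The homology class of a disc in $(W,Y)$ is a pair $\beta=(\nu,\alpha)$. Here $\nu\in\Z$ is the degree over $D$, and $\alpha$ lies in the image of $\pi_2(M,L)$ in $H_2(M,L)$. We have $\mu(\beta)=2\nu+\mu(\alpha)$.

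Let $\Gamma\subset H_2(M,L)$ be the monoid generated by the classes of stable $J$-holomorphic discs. Its nonzero elements have positive area. By Gromov compactness, $\Gamma_E=\{\alpha\in\Gamma\mid\om(\alpha)\leq E\}$ is finite. Consider the monoid
$$
\widehat\Gamma=\{(0,\alpha)\mid\alpha\in\Gamma\}\cup\{(1,\alpha)\mid\om(\alpha)\geq-E\}\cup\{(\nu,\alpha)\mid\nu\geq2\}
$$
and its finite subset $\SC=\SC_0\cup\SC_1$, where
$$
\SC_0=\{(0,\alpha)\mid\alpha\in\Gamma_E\},\qquad \SC_1=\{(1,-\alpha)\mid\alpha\in\Gamma_E\}.
$$
The nonzero elements of $\SC$ have positive $\Omega$-area. Put $\zeta=(1,0)\in\SC_1$.

\begin{Lemma}\label{classes}
\begin{enumerate}
\item The class of every stable $J_\tau$-disc lies in $\widehat\Gamma$.
\item If $\beta_1,\beta_2\in\widehat\Gamma$ and $\beta_1+\beta_2\in\SC$, then $\beta_1,\beta_2\in\SC$.
\item No class in $\SC_1$ contains a stable $J_1$-disc.
\item The only class in $\SC_1$ which contains a stable $J_0$-disc is $\zeta$. The stable $J_0$-discs in this class with one boundary marked point are smooth and regular, and evaluation identifies their moduli space with $Y$.
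\end{enumerate}
\end{Lemma}

\begin{proof}
Each component of a stable disc projects to a constant or to a Blaschke product, so $\nu\geq0$. If $\nu=0$, the stable disc lies in a fibre. If $\nu=1$, one component is the graph of a $\tau K$-disc $u$ and the others lie in fibres, so that $\om(\alpha)\geq\om(u)$. Thus (K1) gives (1), and (K2) gives (3).

If $\tau=0$, $\nu=1$ and $\om(\alpha)\leq0$, then all components project to constants in $M$. With one marked point, only the discs $z\mapsto(z,x)$, $x\in L$, remain. Their linearized operators split into line bundles of Maslov indices $2,0,\dots,0$, and so are surjective. This proves (4).

Part (2) is clear for sums in $\SC_0$. If $(1,\alpha_1)+(0,\alpha_2)=(1,-\alpha)$ with $\alpha\in\Gamma_E$, then $-\alpha_1=\alpha+\alpha_2$ lies in $\Gamma$ and has area at most $E$. Hence $-\alpha_1$ and $\alpha_2$ lie in $\Gamma_E$.
\end{proof}

\section{$A_\infty$ OPERATIONS ON THE UNIVERSAL COVER}

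\subsection{Virtual integration}
Let $\MM_{k+1}(\beta)$ be the space of pairs $(\tau,u)$, where $\tau\in P$ and $u$ is a stable $J_\tau$-disc of class $\beta$ with cyclically ordered boundary marked points $z_0,\dots,z_k$. Put $\ev_i(\tau,u)=(\tau,u(z_i))\in P\times Y$.

\begin{Theorem}[Fukaya--Oh--Ohta--Ono]\label{kur}
Fix bounds on $k$ and $\Omega(\beta)$. Within these bounds, the spaces $\MM_{k+1}(\beta)$ carry Kuranishi structures and continuous families of perturbations with the following properties.
\begin{enumerate}
\item The map $\ev_0$ is submersive on the perturbed spaces, with fibres of virtual dimension $\mu(\beta)+k-2$. Integration along the fibres, $(\ev_0)_!$, is thus defined. It commutes with restriction to $\tau=0$ and to $\tau=1$.
\item Apart from these two ends, the boundary of $\MM_{k+1}(\beta)$ is the union of the spaces
$$
\MM_{k_1+1}(\beta_1)\;{}_{\ev_i}\!\times_{\ev_0}\MM_{k_2+1}(\beta_2),
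$$
where $k_1+k_2=k+1$, $\beta_1+\beta_2=\beta$ and $1\leq i\leq k_1$. They carry the fibre product structures and perturbations.
\item Stokes' formula holds for $(\ev_0)_!$, and integration over a fibre product is iterated integration.
\item The spaces of constant discs are not perturbed.
\end{enumerate}
\end{Theorem}

The Kuranishi structures are constructed in \cite[Theorem 2.16]{fooo3}. The perturbations are constructed in \cite[Proposition 22.3]{fooo2} and its parametrized version in the same chapter, after attaching collars, which we suppress. Part (3) is proved in \cite[Chapters 9 and 10]{fooo2}.

These references fix a relative spin structure, but it serves only to orient the spaces. The charts and perturbations do not involve it. Integration is defined, and (3) is proved, chart by chart with a partition of unity. Without a relative spin structure, the theorem therefore applies to forms with values in the orientation system of the fibres of $\ev_0$. For the same reason we may tensor with any local system pulled back by $\ev_0$.

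Here a form with values in a local system, possibly of infinite rank, is locally a finite sum of ordinary forms times flat sections. On a manifold these forms give a fine resolution of the local system, so they compute its cohomology.

\subsection{Orientation lines}
In the rest of this section we assume (O), which then holds for $Y\subset W$ as well. We place the real orientation line of a virtual vector space of dimension $m$ in degree $-m$, and we always apply the Koszul sign rule.

Let $u$ be a possibly nodal disc in $(W,Y)$, not necessarily holomorphic, with a boundary point $z_0$ called its root. Consider a Cauchy--Riemann operator on the sections of $(u^*TW,u^*TY)$ which vanish at the root. Its index is $\mu(u)$. The orientation line $o_u$ of its index space therefore has degree $-\mu(u)$, and these lines form a local system on the space of rooted discs. If the root of a disc $v$ is attached to a boundary point of $u$, linear gluing gives an isomorphism
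\begin{equation}\label{glue}
o_{u\#v}\cong o_u\otimes o_v .
\end{equation}
It is locally constant in families, and iterated gluings do not depend on the order in which they are made; see \cite[Chapter 8]{fooo1}, \cite[Section 11]{se} and \cite{za}.

\begin{Lemma}
The local system $o$ is trivial on each component of the space of discs with root mapped to a given point $y\in Y$. Thus it defines a line $o_a$ for every $a\in\pi_2(W,Y,y)$.
\end{Lemma}

\begin{proof}
Attaching a fixed disc is a homotopy equivalence between components. By \eqref{glue}, it suffices to consider a loop of discs based at the constant disc. The monodromy of $o$ is then given by $w_2(TY)$ on the torus swept out by the boundaries \cite[Lemma 11.7]{se}. This torus is constant on $S^1\vee S^1$, so it factors through a sphere in $Y$. The loop of discs contracts this sphere in $W$, and (O) applies.
\end{proof}

\subsection{The coefficients}
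For each class $\beta$, define a local system $\RR_\beta$ on $Y$, of degree $\mu(\beta)$, by
$$
\RR_{\beta,y}=\prod_{\tilde y}\;\bigoplus_{a}\;o_a^{-1}.
$$
Here $\tilde y$ runs over the lifts of $y$ to the universal cover $\widetilde Y=\R\times\widetilde L$, and $a$ runs over the elements of $\pi_2(W,Y,y)$ with homology class $\beta$. We write $r(\tilde y,a)$ for the components of an element $r$.

The system $\RR_\beta$ is the direct image of a local system on $\widetilde Y$. The latter is constant, say with fibre $B_\beta$, because $\widetilde Y$ is simply connected. Hence
\begin{equation}\label{shapiro}
H^j(Y;\RR_\beta)=H^j(\widetilde Y;B_\beta)=\Hom\big(H_j(\widetilde L;\R),B_\beta\big).
\end{equation}

A disc $u$ of class $\beta$ whose marked points map to $y_0,\dots,y_k$ determines a map of degree zero
$$
h_u\colon\RR_{\beta_1,y_1}\otimes\dots\otimes\RR_{\beta_k,y_k}\longrightarrow o_u\otimes\RR_{\beta+\beta_1+\dots+\beta_k,\,y_0},
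$$
as follows. Fix a lift $\tilde y_0$. Given classes $a_i\in\pi_2(W,Y,y_i)$, attach $a_i$ to $u$ at $z_i$ to obtain $a\in\pi_2(W,Y,y_0)$. Lift the boundary of this nodal disc to a path starting at $\tilde y_0$, and let $\tilde y_i$ be the point where the path enters the boundary of $a_i$. By \eqref{glue},
$$
r_1(\tilde y_1,a_1)\otimes\dots\otimes r_k(\tilde y_k,a_k)
$$
is an element of $o_u\otimes o_a^{-1}$. The $\tilde y_0$-component of $h_u(r_1,\dots,r_k)$ is the sum of these elements over all $a_1,\dots,a_k$. The sum is finite, because $\tilde y_i$ depends only on $\tilde y_0$ and $a_1,\dots,a_{i-1}$. For $k=0$, every component is the canonical element of $o_u\otimes o_u^{-1}$.

The maps $h_u$ are locally constant in $u$. In particular they extend to the Kuranishi charts, near the zero sets. If $v$ is attached to $u$ at $z_i$, then under \eqref{glue}
\begin{equation}\label{operad}
h_{u\#v}=h_u\circ(1^{\otimes(i-1)}\otimes h_v\otimes1\otimes\dots\otimes1).
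\end{equation}
Indeed, both sides attach the same discs and lift the same boundary path.

\subsection{The operations}
Put
$$
C=C_0\oplus C_1,\qquad C_\nu=\bigoplus_{\beta\in\SC_\nu}\Omega^*(P\times Y;\RR_\beta).
$$
A $j$-form with values in $\RR_\beta$ has {\bf class} $\beta$ and {\bf degree} $j+\mu(\beta)$.

\begin{Proposition}\label{ops}
For any $k_0$ there are $k$-linear operations $\m_k=\sum_{\beta\in\SC}\m_{k,\beta}$ on $C$, of degree $2-k$, for $0\leq k\leq k_0$, with the following properties.
\begin{enumerate}
\item The operation $\m_{k,\beta}$ adds $\beta$ to the sum of the classes of its inputs. Moreover, $\m_{0,0}=0$ and $\m_{1,0}=\pm d$.
\item For $k<k_0$,
$$
\sum(-1)^{\sum_{l<i}(\deg x_l-1)}\,\m_{k_1}\big(x_1,\dots,\m_{k_2}(x_i,\dots,x_{i+k_2-1}),\dots,x_k\big)=0 .
$$
\item Under restriction to $\tau=0$ and $\tau=1$, the operations induce operations $\m^0_{k,\beta}$ and $\m^1_{k,\beta}$ on forms on $Y$.
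\item For $\beta\in\SC_1$ we have $\m^1_{k,\beta}=0$, and $\m^0_{k,\beta}=0$ unless $\beta=\zeta$. Finally, $\m^0_{0,\zeta}\neq0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Realize a smooth domain as the upper half-plane, with $z_0=\infty$ and marked points $t_1<\dots<t_k$, modulo the maps $z\mapsto\lambda z+t$. The virtual tangent space to a fibre of $\ev_0$ is the index space defining $o_u$, plus one line for each $t_i$, minus the lines for $t$ and $\lambda$. Its orientation line is therefore
\begin{equation}\label{orient}
o_u\otimes\sigma_1\otimes\dots\otimes\sigma_k\otimes\sigma_t^{-1}\otimes\sigma_\lambda^{-1},
\end{equation}
where each $\sigma$ is a trivialized line of degree $-1$. This description extends to nodal domains by gluing, with the complex orientations at sphere bubbles. Integration along the fibres has degree zero on forms with values in \eqref{orient}. Thus, for $(k,\beta)\neq(0,0),(1,0)$, the formula
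$$
\m_{k,\beta}(x_1,\dots,x_k)=(\ev_0)_!\,h(\ev_1^*x_1,\dots,\ev_k^*x_k)
$$
defines a map $\bigotimes_i(\sigma_i\otimes C)\to\sigma_\lambda\otimes\sigma_t\otimes C$ of degree zero. Equivalently, it defines a map $C[1]^{\otimes k}\to C[1]$ of degree one. We discard outputs whose class is not in $\SC$. By parts (1) and (2) of Lemma \ref{classes}, discarded terms could never contribute to a class in $\SC$. Let $\m_{1,0}$ be the differential of $C[1]$.

Since $h$ is flat, Stokes' formula expresses the commutator of $\m_{1,0}$ and $\m_{k,\beta}$ as an integral over the boundary. By Theorem \ref{kur} and \eqref{operad}, the face on which $v$ is attached to $u$ at $z_i$ contributes the corresponding composition of two operations.

To find its sign, note that gluing inserts $v$ by the map $z\mapsto t_i+\varepsilon z$, where $\varepsilon>0$ is the normal coordinate of the face. The reparametrization group of $v$ acts simply transitively on the pairs $(t_i,\varepsilon)$. So the line \eqref{orient} for $u\#v$ is obtained from those for $u$ and $v$ and the normal line by using \eqref{glue} and cancelling $\sigma_i\otimes\sigma_\varepsilon$ against the factor $\sigma_t^{-1}\otimes\sigma_\lambda^{-1}$ of $v$. Each face therefore appears with its Koszul sign, times a single sign which is independent of $u$, $v$ and $i$. Reversing the trivialization of $\sigma_\lambda$ negates all operations except $\m_{1,0}$, and so changes this sign. For one of the two trivializations we obtain (2).

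Part (3) follows from Theorem \ref{kur}(1), and the vanishing statements in (4) follow from Lemma \ref{classes}. At $\tau=0$, the space $\MM_1(\zeta)$ is regular and has no boundary. Its virtual integral of the flat section $h$ is thus the ordinary one. As $\ev_0$ is a diffeomorphism, $\m^0_{0,\zeta}=\pm h\neq0$.
\end{proof}

\begin{Remark}\label{scalar}
If $L$ is oriented and relatively spin, the lines $o_u$ have even degree and are trivialized compatibly with \eqref{glue}. We may then take $\RR_\beta=\R$, in degree $\mu(\beta)$, and let $h$ be multiplication. This gives the usual operations of \cite{fooo2}, and Proposition \ref{ops} holds for them too. The operations of class zero are those of the de Rham algebra.
\end{Remark}

\section{PROOF OF THEOREM \ref{main}}

\begin{Proposition}\label{core}
There are a nonzero $\alpha\in\Gamma_E$ and a $j$ with $H_j(\widetilde L;\R)\neq0$ such that $\mu(\alpha)\in\{j+1,2-j\}$.
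\end{Proposition}

\begin{proof}
Suppose not. By \eqref{shapiro}, for every nonzero $\alpha\in\Gamma_E$ and every $\beta$,
\begin{equation}\label{vanish}
H^{2-\mu(\alpha)}(P\times Y;\RR_\beta)=0\qquad\text{and}\qquad H^{\mu(\alpha)-1}(Y;\RR_\beta)=0 .
\end{equation}
A sum of sufficiently many nonzero elements of $\SC$ is never in $\SC$. The sums below are therefore finite, and we can fix $k_0$ so large that Proposition \ref{ops} covers all of their terms. For $b\in C_0$ of degree one with no component of class zero, set
$$
F(b)=\sum_{k\geq0}\m_k(b,\dots,b),\qquad \p_bx=\sum\m_k(b,\dots,b,x,b,\dots,b).
$$
The operator $\p_b$ is $\m_{1,0}$ plus terms which strictly increase the area of the class. The $A_\infty$ relations give
\begin{equation}\label{bianchi}
\p_bF(b)=0 .
\end{equation}

\smallskip
\noindent{\it Step 1: there is a $b$ with $F(b)\in C_1$.}
Let $F(b)_\alpha$ be the component of class $(0,\alpha)$. It is a $(2-\mu(\alpha))$-form, and $F(b)_0=0$. Suppose that $F(b)_\alpha=0$ whenever $\om(\alpha)<a$, where $a>0$. If $\om(\alpha)=a$, then $F(b)_\alpha$ is closed by \eqref{bianchi}, and so it is exact by \eqref{vanish}. For each such $\alpha$, add to $b$ a form $b'_\alpha$ of class $(0,\alpha)$ with $\m_{1,0}b'_\alpha=-F(b)_\alpha$. This removes the components of area $a$ and leaves those of smaller area unchanged. Starting from $b=0$, we reach the desired $b$ in finitely many steps.

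\smallskip
\noindent{\it Step 2: $F(b)$ is $\p_b$-exact.}
By the $A_\infty$ relations, $\p_b^2x$ is a sum of terms having both $x$ and $F(b)$ as inputs. If $x\in C_1$, these terms have $\nu\geq2$ and vanish. So $(C_1,\p_b)$ is a complex.

Let $C'\subset C_1$ be the kernel of restriction to $\tau=1$. It is a subcomplex, by Proposition \ref{ops}(3). It is $d$-acyclic, because $P\times Y$ deformation retracts to $\{1\}\times Y$. Since the filtration by area is finite, it is also $\p_b$-acyclic.

As $b\in C_0$, each term of $F(b)$ with class in $\SC_1$ involves an operation $\m_{k,\beta}$ with $\beta\in\SC_1$. Hence $F(b)\in C'$ by Proposition \ref{ops}(4). By \eqref{bianchi}, $F(b)=\p_b\eta$ for some $\eta\in C_1$ of degree one.

\smallskip
\noindent{\it Step 3: the contradiction.}
Restrict everything to $\tau=0$, keeping the notation. The only operations with class in $\SC_1$ are now the $\m^0_{k,\zeta}$. Also, $\zeta+(0,\alpha)\notin\SC$ for nonzero $\alpha\in\Gamma_E$. Hence
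\begin{equation}\label{unit}
\p_b\eta=F(b)=\m^0_{0,\zeta}\neq0 .
\end{equation}
Let $\eta_\alpha$ be the component of $\eta$ of class $(1,-\alpha)$. It is a $(\mu(\alpha)-1)$-form, so $\eta_0=0$. If $\eta\neq0$, let $a>0$ be the largest value of $\om(\alpha)$ with $\eta_\alpha\neq0$. When $\om(\alpha)=a$, the component of \eqref{unit} of class $(1,-\alpha)$ reads $d\eta_\alpha=0$. By \eqref{vanish}, $\eta_\alpha=\m_{1,0}\xi_\alpha$ for some $\xi_\alpha$.

Replacing $\eta$ by $\eta-\p_b\sum_{\om(\alpha)=a}\xi_\alpha$ preserves \eqref{unit} and removes all components with $\om(\alpha)\geq a$. After finitely many such replacements $\eta=0$, which contradicts \eqref{unit}.
\end{proof}

Every element of $\Gamma$ is the homology class of some $A\in\pi_2(M,L)$. The set $\om(\Gamma)$ is closed and discrete. If $L$ is displaceable, we can therefore choose a displacing Hamiltonian $H$ with $\Gamma_{\|H\|}=\Gamma_{e(L)}$. Lemma \ref{displace} and Proposition \ref{core} now prove Theorem \ref{main}. Using Lemma \ref{shorten} instead gives the corresponding part of Theorem \ref{hofer}. \qed

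\section{HOCHSCHILD COCHAINS OF A MINIMAL MODEL}

Let $\F$ be a field containing $\R$. For an $A_\infty$ algebra $B$ over $\F$, let
$$
\g(B)=\prod_{k\geq0}\Hom(B[1]^{\otimes k},B[1])
$$
be its Hochschild dg Lie algebra, with differential $\delta$. We call $k$ the arity.

Let $\AC$ be a minimal Sullivan algebra over $\F$ with finitely many generators $v_1,\dots,v_r$. They have positive degrees, and we order them so that $dv_i\in\Lambda^{\geq2}(v_1,\dots,v_{i-1})$. Introduce variables $p_i$ of degree $1-|v_i|$. Let $\TT$ be the graded algebra whose homogeneous elements are the homogeneous formal series in the $v_i$ and $p_i$. These are formal polyvector fields, and the Schouten bracket
\begin{equation}\label{schouten}
[f,f']=\sum_i\big(\pm\p_{p_i}f\,\p_{v_i}f'\pm\p_{v_i}f\,\p_{p_i}f'\big)
\end{equation}
makes $\TT[1]$ a graded Lie algebra. The differential of $\AC$ is the vector field $Q=\sum\pm(dv_i)\,p_i$.

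We recall Kontsevich's formality theorem \cite[Sections 6 and 7]{ko}, in the graded form of \cite{cf}. There is an $L_\infty$ morphism $U=(U_s)_{s\geq1}$ from the polynomial elements of $\TT[1]$ to the Hochschild cochains of $\AC$, both taken with $d=0$. Its linear part $U_1$ is the Hochschild--Kostant--Rosenberg (HKR) map. The value $U_s(\gamma_1,\dots,\gamma_s)(a_1,\dots,a_m)$ is a sum, with real weights, over directed graphs whose vertices carry the $\gamma_l$ and the $a_l$. Each edge has a label $i$, which is summed over. It applies $\p_{p_i}$ to its source and $\p_{v_i}$ to its target. The results are multiplied and the $p_i$ are set to zero. We need two properties.
\begin{itemize}
\item[(G1)] A graph of nonzero weight has $2s+m-2$ edges. No edge joins a vertex to itself, and no two edges have the same source and the same target.
\item[(G2)] If $s\geq2$ and some vertex has exactly one outgoing edge and at most one incoming edge, then the weight is zero \cite[Section 7.3]{ko}.
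\end{itemize}

Twisting $U$ by $Q$ is standard; see \cite{ko,cr}. We check that the result converges on formal series and computes the full product $\g(\AC)$.

\begin{Proposition}\label{formal}
There is an $L_\infty$ quasi-isomorphism from $(\TT[1],[Q,\cdot])$ to $\g(\AC)$ whose linear part is the HKR map.
\end{Proposition}

\begin{proof}
Consider an edge between two vertices carrying $Q$. Since $dv_i$ involves only earlier generators, its label must be smaller than the label of the edge leaving its target. So a graph with a directed cycle of $Q$-vertices contributes zero. With (G1), this shows that $U_q(Q,\dots,Q)=0$ for $q\geq2$. Consequently
$$
U^Q_s(\gamma_1,\dots,\gamma_s)=\sum_{q\geq0}\frac1{q!}\,U_{q+s}(Q,\dots,Q,\gamma_1,\dots,\gamma_s)
$$
defines an $L_\infty$ morphism to $\g(\AC)$ on polynomial elements. The sums are finite: if $\gamma_l$ is a monomial with $k_l$ factors $p_i$, then by (G1) a nonzero term of arity $m$ has
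\begin{equation}\label{count}
q=k_1+\dots+k_s+2-2s-m .
\end{equation}

\smallskip
\noindent{\it Convergence.}
Put $\epsilon_i=2^{i-r-1}$, and define an additive weight on monomials by $w(v_i)=1-\epsilon_i$ and $w(p_i)=-w(v_i)$. Every monomial of $(dv_i)p_i$ has weight at least $2(1-\epsilon_{i-1})-(1-\epsilon_i)=1$, and graphs preserve the total weight. Fix monomials $a_1,\dots,a_m$ and the degrees of the monomials $\gamma_l$. By \eqref{count}, every monomial of $U^Q_s(\gamma_1,\dots,\gamma_s)(a_1,\dots,a_m)$ has weight at least
$$
\sum_l\big(w(\gamma_l)+k_l\big)+2-2s-m .
$$
Each factor $v_i$ or $p_i$ of $\gamma_l$ contributes at least $\epsilon_1$ to this sum. On the other hand, the output has a fixed degree, and in $\AC$ weight is bounded by degree. So only finitely many tuples of monomials $\gamma_l$ contribute. Thus $U^Q$ extends to formal series. The $L_\infty$ relations extend as well, since on given inputs they involve only finitely many monomials.

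\smallskip
\noindent{\it The linear part.}
Consider a graph of nonzero weight in $U_{q+1}(Q,\dots,Q,\gamma)$, with $q\geq1$. By (G2), every $Q$-vertex has at least two incoming edges. By (G1), at most one of them comes from $\gamma$. So every $Q$-vertex receives an edge from another $Q$-vertex, and there is a directed cycle of them. Hence $U^Q_1=U_1$.

Since $\AC$ is graded commutative, $U_1$ is obtained, up to a shift, by applying $\Hom_{\AC}(\,\cdot\,,\AC)$ to the HKR map on Hochschild chains,
$$
\bigoplus_k\AC\otimes\AC[1]^{\otimes k}\longrightarrow\AC\otimes\Lambda(\bar v_1,\dots,\bar v_r),\qquad |\bar v_i|=|v_i|-1 .
$$
Give $v_i$ and $\bar v_i$ positive integer weights which grow so fast with $i$ that $d$ strictly lowers weight. This defines increasing, exhaustive filtrations which are bounded below. On the associated graded complexes we have the HKR quasi-isomorphism for $d=0$. So the displayed map is a quasi-isomorphism. Both sides are semifree $\AC$-modules, the right side because $dv_i$ involves only earlier generators. The map is therefore a homotopy equivalence of $\AC$-modules, and its dual $U_1$ is a quasi-isomorphism.
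\end{proof}

We will use two more standard facts.

\begin{itemize}
\item[(D1)] Consider dg Lie algebras with finite filtrations $\g=F_1\supset F_2\supset\cdots$ satisfying $[F_i,F_j]\subset F_{i+j}$. A filtered $L_\infty$ morphism between them which is a quasi-isomorphism on the associated graded complexes induces a bijection on gauge classes of Maurer--Cartan elements \cite{dr}.
\item[(D2)] Every $A_\infty$ algebra $B$ over a field is $A_\infty$-isomorphic to the direct sum of a minimal $A_\infty$ algebra $\mathcal H$ on $H^*(B)$ and an acyclic complex with no higher operations. Up to isomorphism, $\mathcal H$ depends only on the quasi-isomorphism type of $B$ \cite[Section 5]{ka}.
\end{itemize}

In the situation of (D2), we can extend cochains by zero and then conjugate by the isomorphism. This gives a morphism of dg Lie algebras
\begin{equation}\label{extend}
\g(\mathcal H)\longrightarrow\g(B).
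\end{equation}
It preserves the decreasing filtration by arity. On each graded piece it is the quasi-isomorphism $\Hom(\mathcal H^{\otimes k},\mathcal H)\to\Hom(B^{\otimes k},B)$.

\section{PROOF OF THEOREM \ref{elliptic}}

Assume that $L$ is oriented, relatively spin and rationally elliptic. The minimal model $\AC$ of $Y=S^1\times L$ is $\Lambda V$ with one more closed generator, of degree one.

By Lemma \ref{classes}(2), $R=\bigoplus_{\beta\in\SC}\R\,T^\beta$ is a quotient of the monoid ring of $\widehat\Gamma$. We give $T^\beta$ the even degree $\mu(\beta)$. The partition of $\SC$ splits $R$ into a subring $R_0$ and an ideal $R_1$ with $R_1^2=0$. The maximal ideals $\n\subset R$ and $\n_0\subset R_0$ are nilpotent. The element $z=T^\zeta$ has degree two and satisfies $z\n=0$.

For a nonnegatively graded $A_\infty$ algebra $B$, consider the following property of $\g=\g(B)$.

\begin{itemize}
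\item[$(*)$] There are a Maurer--Cartan element $x\in\g\otimes\n_0$ and a cocycle $c\in\g$ of degree $-1$, with nonzero component $c_0\in B^0$ of arity zero, such that $x$ and $x+zc$ are gauge equivalent in $\g\otimes\n$.
\end{itemize}

The element $c_0$ depends only on the cohomology class of $c$, because $B^{-1}=0$. Property $(*)$ also makes sense for $\g=\TT[1]$, where $c_0$ is the constant term of $c$.

Theorem \ref{kur} provides only finitely many operations at a time, so we need a truncated version. Let $\hbar$ be the least area of a nonzero class in $\SC$. The components of arity $k$ and class $\beta$ with $k+\Omega(\beta)/\hbar>N$ form a dg Lie ideal $I_N\subset\g\otimes\n$. We write $(*)_N$ for property $(*)$ with all its equations read modulo $I_N$. We always take $N>\Omega(\zeta)/\hbar$.

\begin{Lemma}\label{geometric}
The dg Lie algebra $\g(\Omega^*(Y))$ has property $(*)_N$ for every $N$.
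\end{Lemma}

\begin{proof}
Use the operations of Remark \ref{scalar}, with $k_0>N$. They are linear over $\Omega^*(P)$, since all the $\ev_i$ have the same component in $P$. Thus $\sum_{k,\,\beta\neq0}\m_{k,\beta}T^\beta$ has the form $x^\tau+d\tau\,\xi^\tau$, where $x^\tau$ and $\xi^\tau$ are smooth families of cochains on $\Omega^*(Y)$. Modulo $I_N$, the $A_\infty$ relations say that each $x^\tau$ is a Maurer--Cartan element and that
$$
\tfrac{d}{d\tau}x^\tau=\pm\big(\delta\xi^\tau+[x^\tau,\xi^\tau]\big).
$$
This is a pseudo-isotopy. As $\n$ is nilpotent, a finite sum of iterated integrals of $\xi^\tau$ gives a gauge equivalence $x^0\sim x^1$; compare \cite[Theorem 8.2]{fu2}.

By Proposition \ref{ops}(4), $x^1$ has coefficients in $\n_0$, while $x^0=x+zc$, where $x$ has coefficients in $\n_0$ and $c_0\neq0$. The $R_1$-part of the Maurer--Cartan equation for $x^0$ is $z\,\delta c=0$. Reducing $x^0\sim x^1$ modulo $R_1$ gives $x\sim x^1$ over the subring $R_0$. Hence $x\sim x+zc$.
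\end{proof}

\begin{Lemma}\label{transfer}
Property $(*)$ passes from the target to the source of the morphism of Proposition \ref{formal}. Property $(*)_N$ passes from the target to the source of \eqref{extend}.
\end{Lemma}

\begin{proof}
Call the morphism $\Phi$ and filter by the powers of the maximal ideal. Then (D1) applies over $R_0$ and over $R$. In the truncated case this uses that \eqref{extend} is a quasi-isomorphism on each truncation by arity. Choose a Maurer--Cartan element $x'$ over $R_0$ with $\Phi_*x'\sim x$, and a cocycle $c'$ with $\Phi_1c'$ cohomologous to $c$. Then $c'_0\neq0$. Since $z\n=0$,
$$
\Phi_*(x'+zc')=\Phi_*x'+z\Phi_1c'\sim x+zc\sim x\sim\Phi_*x' .
$$
By the injectivity in (D1), $x'+zc'\sim x'$.
\end{proof}

\begin{Lemma}\label{limit}
Over some field $\F\supset\R$, the dg Lie algebra $(\TT[1],[Q,\cdot])$ associated with $\AC\otimes\F$ has property $(*)$.
\end{Lemma}

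\begin{proof}
Let $\mathcal H$ be the common minimal $A_\infty$ algebra of $\Omega^*(Y)$ and $\AC$. By Lemmas \ref{geometric} and \ref{transfer}, $\g(\mathcal H)$ has property $(*)_N$ for all $N$.

As $\mathcal H$ is finite dimensional, $(*)$ is a system of polynomial equations. The unknowns are the coordinates of $x$, of $c$ and of the logarithm of the gauge transformation, together with an inverse of $c_0\in\mathcal H^0=\R$. Each equation involves finitely many unknowns. Every finite subsystem has a real solution, so the equations generate a proper ideal of the polynomial ring. Let $\F$ be the residue field of a maximal ideal containing it. Then $\g(\mathcal H\otimes\F)$ has property $(*)$. Applying \eqref{extend}, so does $\g(\AC\otimes\F)$. Lemma \ref{transfer} finishes the proof.
\end{proof}

We can now complete the argument. Let $x=\sum x_\alpha T^{(0,\alpha)}$ and $c$ be given by Lemma \ref{limit}. Here $\alpha$ runs over the nonzero elements of $\Gamma_E$, and $x_\alpha$ has degree $2-\mu(\alpha)$ in $\TT$. Write the gauge transformation taking $x$ to $x+zc$ as $e^\eta g_0$, where $g_0$ is defined over $R_0$ and $\eta$ has coefficients in $R_1$. Reduction modulo $R_1$ shows that $g_0$ fixes $x$. Since $R_1^2=0$, we obtain
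$$
zc=[\eta,Q+x].
$$
The left side has a nonzero constant term. By \eqref{schouten}, this forces $Q+x$ to have a nonzero linear term in the variables $v_i$ and $p_i$. The vector field $Q$ has none. So some $x_\alpha$ contains a monomial $v_i$ or $p_i$. With $j=|v_i|$, a comparison of degrees gives $\mu(\alpha)=2-j$ in the first case and $\mu(\alpha)=j+1$ in the second.

If $v_i$ is the generator coming from $S^1$, then $j=1$, and $\mu(\alpha)=2$ because $\mu$ is even. Otherwise $V^j\neq0$. Choosing $K$ and $E$ as at the end of Section 5 proves Theorem \ref{elliptic} and the remaining part of Theorem \ref{hofer}. \qed

\begin{thebibliography}{99}

\bibitem{ab} M. Abouzaid, Nearby Lagrangians with vanishing Maslov class are homotopy equivalent, \emph{Invent. Math.} 189 (2012).

\bibitem{bc} P. Biran and O. Cornea, Rigidity and uniruling for Lagrangian submanifolds, \emph{Geom. Topol.} 13 (2009).

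\bibitem{bu} L. Buhovsky, The Maslov class of Lagrangian tori and quantum products in Floer cohomology, \emph{J. Topol. Anal.} 2 (2010).

\bibitem{cr} D. Calaque and C. Rossi, \emph{Lectures on Duflo isomorphisms in Lie algebra and complex geometry}, EMS, 2011.

\bibitem{cf} A. Cattaneo and G. Felder, Relative formality theorem and quantisation of coisotropic submanifolds, \emph{Adv. Math.} 208 (2007).

\bibitem{ch} Yu. Chekanov, Lagrangian intersections, symplectic energy, and areas of holomorphic curves, \emph{Duke Math. J.} 95 (1998).

\bibitem{cm} K. Cieliebak and K. Mohnke, Punctured holomorphic curves and Lagrangian embeddings, \emph{Invent. Math.} 212 (2018).

\bibitem{da} M. Damian, Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds, \emph{Comment. Math. Helv.} 87 (2012).

\bibitem{dr} V. Dolgushev and C. Rogers, A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras, \emph{J. Algebra} 430 (2015).

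\bibitem{eems} T. Ekholm, Y. Eliashberg, E. Murphy and I. Smith, Constructing exact Lagrangian immersions with few double points, \emph{Geom. Funct. Anal.} 23 (2013).

\bibitem{fu1} K. Fukaya, Application of Floer homology of Lagrangian submanifolds to symplectic topology, in \emph{Morse theoretic methods in nonlinear analysis and in symplectic topology}, Springer, 2006.

\bibitem{fu2} K. Fukaya, Cyclic symmetry and adic convergence in Lagrangian Floer theory, \emph{Kyoto J. Math.} 50 (2010).

\bibitem{fooo1} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.

\bibitem{fooo2} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, \emph{Kuranishi structures and virtual fundamental chains}, Springer, 2020.

\bibitem{fooo3} K. Fukaya, Y.-G. Oh, H. Ohta and K. Ono, Construction of Kuranishi structures on the moduli spaces of pseudo-holomorphic disks: II, \emph{Adv. Math.} 442 (2024), arXiv:1808.06106.

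\bibitem{gr} M. Gromov, Pseudo holomorphic curves in symplectic manifolds, \emph{Invent. Math.} 82 (1985).

\bibitem{ir} K. Irie, Chain level loop bracket and pseudo-holomorphic disks, \emph{J. Topol.} 13 (2020).

\bibitem{ka} H. Kajiura, Noncommutative homotopy algebras associated with open strings, \emph{Rev. Math. Phys.} 19 (2007).

\bibitem{ks} O. Kedar and J. Solomon, The Fukaya $A_\infty$ algebra of a non-orientable Lagrangian, arXiv:2211.05439.

\bibitem{ke} E. Kerman, Action selectors and Maslov class rigidity, \emph{Int. Math. Res. Not.} (2009).

\bibitem{ko} M. Kontsevich, Deformation quantization of Poisson manifolds, \emph{Lett. Math. Phys.} 66 (2003).

\bibitem{li1} S. Li, The topology of Lagrangian submanifolds via open-closed string topology, arXiv:2604.08481.

\bibitem{li2} S. Li, Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$, arXiv:2611.06574.

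\bibitem{oh} Y.-G. Oh, Gromov--Floer theory and disjunction energy of compact Lagrangian embeddings, \emph{Math. Res. Lett.} 4 (1997).

\bibitem{po1} L. Polterovich, The Maslov class of the Lagrange surfaces and Gromov's pseudo-holomorphic curves, \emph{Trans. Amer. Math. Soc.} 325 (1991).

\bibitem{po2} L. Polterovich, The surgery of Lagrange submanifolds, \emph{Geom. Funct. Anal.} 1 (1991).

\bibitem{se} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem{vi} C. Viterbo, A new obstruction to embedding Lagrangian tori, \emph{Invent. Math.} 100 (1990).

\bibitem{za} F. Zapolsky, The Lagrangian Floer-quantum-PSS package and canonical orientations in Floer theory, arXiv:1507.02253.

\end{thebibliography}

\end{document}
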